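\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\cT}{\mathcal T}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\dep}{\operatorname{dep}}
\newcommand{\Pl}{\operatorname{Pl}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}

\begin{document}

\title{Peak reduction for Thurston maps and the complexity of Thurston equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two equivalent Thurston maps can be joined by a sequence of conjugations along which the size of the map stays under polynomial control. It follows that Thurston equivalence is decidable in polynomial time when the degree and the number of marked points are bounded, and in polynomial space in general. We also prove a matching lower bound: the general problem is PSPACE-complete.
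\end{abstract}

\maketitle

\section{Introduction}

A marked Thurston map is a branched self-covering of $S^2$ together with a finite forward invariant set containing its critical values. Two such maps are \emph{Thurston equivalent} if they are conjugate up to isotopy relative to the marked sets. A Thurston map has a finite description, so one may ask whether equivalence can be decided, and then at what cost.

The first question has been answered. Bonnot, Braverman and Yampolsky \cite{BBY} showed that equivalence to a rational map is decidable. Selinger and Yampolsky \cite{SY} made the canonical geometrization constructive, and decided equivalence when all of its pieces have hyperbolic orbifolds. This restriction was removed by Bartholdi and Dudko \cite{BD1,BD2} and by Rafi, Selinger and Yampolsky \cite{RSY}. These algorithms use exhaustive searches that come with no estimate of their length.

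Quantitative results are known for special families. These include twisted quadratic polynomials \cite{BN}, certain fixed mapping class bisets \cite{BD3}, and the rationality of nearly Euclidean maps \cite{FPP}. Work in progress of Kahn and D.~Thurston on maps with four postcritical points is mentioned in \cite{KP}. For homeomorphisms see \cite{Bell}. We know of no earlier complexity bound, upper or lower, for the general problem. We show:

\medskip\noindent
{\bf Main Theorem I.} {\it There is a polynomial $p$ with the following property. Thurston equivalence of two marked Thurston maps of degree $d$ with $n$ marked points, given by descriptions of length at most $N$, can be decided in time $N^{p(d,n)}$. It can also be decided in space polynomial in $d$, $n$ and $\log N$.}

\medskip\noindent
Thus the problem is in P for fixed $d$ and $n$, with no hypothesis on obstructions or orbifolds. A description is a wreath recursion or a piecewise linear model.

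The theorem comes from a statement about conjugacy classes, in the spirit of peak reduction in free groups and of summit sets in braid groups. Let $\|f\|$ be the distance by which the pullback map of $f$ moves a base point of Teichm\"uller space. For fixed $d$ and $n$ it is at most a multiple of $\log N$.

\medskip\noindent
{\bf Main Theorem II.} {\it There is a polynomial $p$ with the following property. Let $f$ and $g$ be equivalent Thurston maps of degree $d$ with $n$ marked points, and let $D=\max(1,\|f\|,\|g\|)$. Then there are Thurston maps $f=f_0,f_1,\dots,f_m=g$ and mapping classes $h_j$ such that
$$f_{j+1}=h_j^{-1}f_jh_j\qquad\text{and}\qquad \|f_j\|,\ \|h_j\|\le p(d,n)\,D .$$}

\noindent
It is natural to ask for polynomial time without bounding $d$ and $n$. This is impossible unless $\mathrm P=\mathrm{PSPACE}$:

\medskip\noindent
{\bf Main Theorem III.} {\it Thurston equivalence is {\rm PSPACE}-complete. This remains true for maps whose marked set is the postcritical set.}

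\medskip
The proof of Main Theorem II follows the decomposition scheme of \cite{SY,BD2,RSY} and relies on Selinger's description of canonical obstructions \cite{Sel}. We never estimate the speed at which Thurston's iteration converges. Instead we show that an orbit passes only through conjugates of controlled size until it exhibits an obstruction, and then we count such conjugates. The twisting about the obstruction is controlled by the Steinitz lemma.

\section{Geometric preliminaries}

\subsection*{Conventions}
Fix $d\ge2$ and $n\ge4$; for $n\le3$ the mapping class group is finite and the problem is trivial. The letters $c,C,\eps$ denote positive absolute constants. For $R\ge1$ we write $A\lesssim R$ if $A\le p(d,n)R$ for a universal polynomial $p$. A phrase such as ``$\lesssim R$-adapted'' means ``$R'$-adapted for some $R'\lesssim R$''. Only a bounded number of such estimates are ever composed. The one induction whose length depends on $n$, in Proposition~\ref{p:first}, has additive errors.

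A \emph{marked sphere} is a pair $(S^2,Q)$ with $3\le\#Q\le n$. A \emph{curve} is an isotopy class of simple closed curves in $S^2\sm Q$ with at least two marked points on each side. A \emph{multicurve} $\Gamma$ is a set of disjoint curves, possibly empty; it has at most $n-3$ elements. Let $G$ be the mapping class group, which may permute $Q$. Let $\ZZ^\Gamma\subset G$ be the group generated by the Dehn twists about $\Gamma$. For $t\in\ZZ^\Gamma$, let $|t|$ be the largest absolute value of its coordinates $t_\gamma$.

\subsection*{Teichm\"uller space}
The distance $d_T$ on the Teichm\"uller space $\cT=\cT(S^2,Q)$ is the logarithm of the extremal dilatation. We write $\ell_x$ and $\Ext_x$ for hyperbolic and extremal length at $x\in\cT$. The \emph{depth} of $x$ is
$$\dep(x)=\log\bigl(1+\max_\alpha 1/\ell_x(\alpha)\bigr),$$
and is $0$ if $\#Q=3$. We use the following facts; see \cite{Hub,Ker,Min,Mas}.
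\begin{itemize}
\item[(T1)] $e^{d_T(x,y)}=\sup_\alpha \Ext_x(\alpha)/\Ext_y(\alpha)$. The functions $\log\ell_x(\alpha)$ and $\dep(x)$ are $1$-Lipschitz.
\item[(T2)] $i(\alpha,\beta)^2\le\Ext_x(\alpha)\Ext_x(\beta)$. Curves of length less than $1/2$ are disjoint.
\item[(T3)] $\ell/\pi\le\Ext\le(\ell/2)e^{\ell/2}$.
\item[(T4)] For $R\ge1$, the part of moduli space where $\dep\le R$ has diameter at most $C(R+\log n)$ (Rafi and Tao \cite[Theorem A]{RT}).
\end{itemize}

Identify $Q$ with the roots of unity of order $\#Q$ in $\hat\CC$. This gives a base point $o\in\cT$. Let $\beta_j$ be the curve surrounding the $j$-th arc of the unit circle between consecutive marked points. Let $k(\alpha)=\frac12\sum_j i(\alpha,\beta_j)$ be the least number of crossings of $\alpha$ with the unit circle.

\begin{lemma}\label{l:base}
We have $\Ext_o(\alpha)\le Cn^2k(\alpha)^2$ and $\dep(o)\lesssim1$. For every $y\in\cT$,
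\begin{equation}\label{e:fill}
d_T(o,y)\le\log\bigl(Cn^4\max_j\Ext_y(\beta_j)\bigr).
\end{equation}
If $\dep(x)\le R$, then $d_T(x,go)\lesssim R$ for some $g\in G$.
\end{lemma}

\begin{proof}
Space the crossings of $\alpha$ evenly in the middle thirds of the arcs, and join them by circular arcs orthogonal to the unit circle. The result has an annular neighborhood of spherical width at least $c/(nk(\alpha))$. The length-area inequality gives the first bound. In particular $\Ext_o(\beta_j)\le Cn^2$, so (T2) and (T3) give $\dep(o)\lesssim1$. By (T2) again, $\Ext_o(\alpha)\le Cn^4\Ext_y(\alpha)\max_j\Ext_y(\beta_j)$, and \eqref{e:fill} follows from (T1). The last claim is (T4).
\end{proof}

\subsection*{Quasiconformal interpolation}
Let $A=\{e^{-2\pi}<|w|<1\}$. The following is a standard consequence of compactness and the extension theorem \cite[II.8]{LV}.
\begin{itemize}
\item[(Q)] Let $h:A\to\CC^*$ be a $K$-quasiconformal embedding homotopic to the inclusion. There is a $K'$-quasiconformal embedding of the unit disk which agrees with $h$ near the unit circle and is complex linear on $\{|w|\le s\}$. Here $K'$ and $s>0$ depend only on $K$.
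\end{itemize}
Applying (Q) in each of several disjoint disks gives:

\begin{lemma}\label{l:cap}
Suppose that two complex structures on a marked sphere agree outside some disjoint disks, each containing at most one marked point. Suppose that they also agree on an unmarked collar of modulus $1$ inside the boundary of each disk. Then their distance in $\cT$ is at most $c$.
\end{lemma}

\section{Thurston maps}

\subsection*{Pullback}
A \emph{map of marked spheres} $F:(S^2,Q_1)\to(S^2,Q_2)$ is an orientation-preserving branched covering such that $Q_2$ contains $F(Q_1)$ and all critical values. We identify $F$ with $F\circ\phi$ when $\phi$ is isotopic to the identity rel $Q_1$. Pulling back complex structures gives a $1$-Lipschitz map $\sigma_F:\cT(S^2,Q_2)\to\cT(S^2,Q_1)$. For a self-map, put
$$\delta_F(x)=d_T(x,\sigma_Fx),\qquad \|F\|=\delta_F(o).$$

A \emph{Thurston map} is a self-map $f$ of degree $d$ with $\#Q=n$. For $h\in G$ we have $\sigma_h=h^{-1}$. We write $f^h=h^{-1}fh$, so that $\|f^h\|=\delta_f(ho)$. Thurston equivalence is conjugacy under $G$.

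A \emph{pullback} of a curve $\eta$ is a curve $\gamma$ represented by a component of $F^{-1}(\eta)$. Let $M(\gamma,\eta)$ be the sum of the reciprocal degrees of all such components. For a pullback we have
\begin{equation}\label{e:pull}
\ell_{\sigma_Fx}(\gamma)\le\deg F\cdot\ell_x(\eta),\qquad \Ext_{\sigma_Fx}(\gamma)\le\deg F\cdot\Ext_x(\eta).
\end{equation}
Theorem 7.1 of Douady and Hubbard \cite{DH} compares short geodesics before and after extra punctures are filled in. Applied to the punctures $F^{-1}(Q_2)\sm Q_1$, it gives
\begin{equation}\label{e:DH}
\frac1{\ell_{\sigma_Fx}(\gamma)}\le\sum_{\ell_x(\eta)<1/2}\frac{M(\gamma,\eta)}{\ell_x(\eta)}+Cn\deg F .
\end{equation}
In particular
\begin{equation}\label{e:dep}
\dep(\sigma_Fx)\le\dep(x)+\log(Cn\deg F).
\end{equation}
This includes the case where $F$ is the identity and $\sigma_F$ forgets marked points.

Let $F$ be a self-map. A multicurve is \emph{stable} if it contains all pullbacks of its curves. It is an \emph{obstruction} if the corresponding submatrix of $M$ has an eigenvalue $\ge1$. It is a \emph{simple} obstruction if it is the support of a nonzero vector $v\ge0$ with $Mv\ge v$. Every obstruction contains a simple one.

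An \emph{invariant obstruction} is a stable simple obstruction or the empty multicurve. Each of its curves is a pullback of one of its curves. If $Mv\ge v\ge0$, the vectors $M^kv$ increase. Hence, if the support of $v$ and its iterated pullbacks form a multicurve, that multicurve is an invariant obstruction.

\subsection*{Decompositions}
The components $Y$ of $S^2\sm\Gamma$ are called \emph{pieces}. Let $Q_Y$ consist of $Q\cap Y$ and, from each complementary disk of $Y$, the point of $Q$ with the least index. Put
$$\cT_\Gamma=\prod_Y\cT(S^2,Q_Y),$$
with distance and depth given by the maximum over the factors. The forgetful map $\pi_\Gamma:\cT\to\cT_\Gamma$ is $1$-Lipschitz and $\ZZ^\Gamma$-invariant. We write $\pi$ when $\Gamma$ is understood. If $\Gamma\subset\Gamma'$, then $\pi_{\Gamma'}$ factors through $\pi_\Gamma$.

Let $\Gamma$ be stable for $F$, and let $Y$ be a piece. Exactly one component $Y'$ of $S^2\sm F^{-1}(\Gamma)$ has at most one point of $Q_Y$ in each complementary disk. It is mapped onto a piece, which we denote $F_*Y$. Extend $F|_{Y'}$ over the complementary disks by coning, using the marked point as the cone point when there is one. We obtain Pilgrim's \emph{patched map} \cite{Pil}
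$$F_Y:(S^2,Q_Y)\to(S^2,Q_{F_*Y}).$$
The patched maps define $\sigma_\Gamma:\cT_\Gamma\to\cT_\Gamma$ by $(\sigma_\Gamma z)_Y=\sigma_{F_Y}(z_{F_*Y})$, and we put $\delta_\Gamma(z)=d_T(z,\sigma_\Gamma z)$. They do not change when $F$ is replaced by $F\circ t$ with $t\in\ZZ^\Gamma$. Patching commutes with composition and with further decomposition.

Composing the patched maps along a cycle of $F_*$ gives a \emph{first return map}. Call a self-map \emph{admissible} if it is a composition of at most $n$ maps of marked spheres, each of degree at most $d$. The first return maps of a Thurston map are admissible.

Let $\Gamma$ be an invariant obstruction for $f$. Let $\Delta$ be an invariant obstruction for the first return map of a piece $Y$ of period $k$, and regard its curves as lying in $Y$. Denote by $\Gamma\vee\Delta$ the union of $\Gamma$, $\Delta$ and all iterated $f$-pullbacks of $\Delta$. It is a multicurve, since the new curves in each piece form the pullback of $\Delta$ by one composition of patched maps.

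It is also an invariant obstruction for $f$. Indeed, $\Delta$ supports a vector with $M^kv\ge v$, and then $u=v+Mv+\dots+M^{k-1}v$ satisfies $Mu\ge u$.

\subsection*{Canonical obstructions}
A \emph{$(2,2,2,2)$-map} $F$ is one whose orbifold has that signature. It has four postcritical points $P$ and an associated integer matrix. The forgetful map $x\mapsto\bar x\in\cT(S^2,P)=\HH$ semiconjugates $\sigma_F$ to a M\"obius isometry $A_F$ determined by this matrix \cite[\S9]{DH}.

The curves of $(S^2,P)$ correspond to rational boundary points of $\HH$, called \emph{slopes}. A slope that pulls back to itself is fixed by $A_F$. If the eigenvalues of the matrix are not integers, no slope is fixed. If they are equal, $A_F$ is parabolic or the identity.

\begin{definition}
A self-map $F$ of a marked sphere is \emph{elementary} in each of the following cases:
\begin{enumerate}
\item $F$ is a periodic or pseudo-Anosov mapping class;
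\item $\deg F\ge2$, $F$ is not a $(2,2,2,2)$-map, and $F$ has no obstruction;
\item $F$ is a $(2,2,2,2)$-map whose eigenvalues are equal or non-integer, and each curve of each simple obstruction has two points of $P$ on either side.
\end{enumerate}
An invariant obstruction is \emph{terminal} if all its first return maps are elementary.
\end{definition}

The \emph{canonical obstruction} $\Gamma_F$ consists of the curves whose lengths tend to $0$ along an orbit of $\sigma_F$.

\begin{theorem}[Selinger \cite{Sel}; see also {\cite[\S3]{SY}}]\label{t:sel}
Let $\deg F\ge2$. Then $\Gamma_F$ is an invariant obstruction whose first return maps of degree at least $2$ are elementary. It is contained in every invariant obstruction with this property. In particular, $F$ is elementary if $\Gamma_F=\emptyset$.
\end{theorem}

\begin{corollary}\label{c:star}
A Thurston map $f$ has a smallest terminal multicurve $\Gamma^*(f)$. In particular, $\Gamma^*(f^h)=h^{-1}\Gamma^*(f)$.
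\end{corollary}

\begin{proof}
A homeomorphism has a smallest invariant multicurve whose first return maps are periodic or pseudo-Anosov, namely its canonical reduction system \cite{BLM}. Using the operation $\vee$, add to $\Gamma_f$ the canonical reduction system of each homeomorphic first return map. The result is terminal. Any terminal multicurve contains $\Gamma_f$, hence contains these reduction systems, hence contains their pullbacks.
\end{proof}

\subsection*{Algorithmic preliminaries}
Let $a_1,\dots,a_n$ be the radial loops from $0$ around the points of $Q$. Join $0$ to its $d$ preimages by paths in $S^2\sm Q$. The lifts of $a_j$, closed up by these paths, give a permutation of the preimages and $d$ words in the $a_i$. These data form a \emph{wreath recursion} for $f$. Its total length $N$ is at least $dn$.

Two recursions describe the same map if and only if they differ by renumbering the preimages and changing the connecting paths \cite{Kam,BD2}. A piecewise linear description, as used in \cite{BBY,SY}, is turned into a recursion in polynomial time by tracing lifts.

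\begin{lemma}\label{l:size}
If $f$ has a recursion of length $N$, then $\|f\|\lesssim\log N$.
\end{lemma}

\begin{proof}
Pull back the spherical metric by $f$. The resulting metric has area $4\pi d$ and conformal class $\sigma_fo$. A curve $\alpha$ therefore has a simple representative of length $L$ with $L^2\le Cd\Ext_{\sigma_fo}(\alpha)$. We have $L\ge c/n$, since otherwise $\alpha$ lies in a disk with at most one marked point.

Consider the preimages of the disks of radius $1/n$ about $Q$. Each is a disk which is unmarked except possibly at its center. An embedded arc in such a disk can be pushed onto the boundary, where it makes at most one turn. Do this for each arc of $\alpha$ that reaches half the radius. The length grows by a factor of at most $Cd$, and the image of the new loop stays at distance $1/(2n)$ from $Q$.

This image is a word of length at most $(Cdn)^CL$. The recursion then gives $k(\alpha)\le(Cdn)^CNL$. By Lemma~\ref{l:base},
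$$\Ext_o(\alpha)\le(Cdn)^CN^2\Ext_{\sigma_fo}(\alpha),$$
and (T1) finishes the proof.
\end{proof}

\begin{lemma}\label{l:code}
Let $B\ge1$. The following objects can be encoded by strings of $\lesssim B$ bits:
\begin{itemize}
\item multicurves all of whose curves satisfy $\Ext_o\le e^B$;
\item mapping classes $h$ with $\|h\|\le B$;
\item Thurston maps $f$ with $\|f\|\le B$.
\end{itemize}
From the code one can write out, in working space $\lesssim B$, words for the curves, the words $h(a_j)$, or a recursion for $f$.
\end{lemma}

\begin{proof}
By (T2), a curve with $\Ext_o\le e^B$ has $\log k\lesssim B$. Record in binary the number of its segments joining each pair of arcs of the unit circle through each hemisphere. The curve can be traced from these numbers using a bounded number of counters.

A mapping class $h$ is determined by the image of the unit circle with its labelled marked points. The curves $h(\beta_j)$ have $\log k\lesssim B$, so the same bound holds for the arcs they surround. Encode the image circle in the same way, allowing segments to end at marked points. Tracing it checks that a string is a valid code and produces the words $h(a_j)$.

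For $f$, consider the preimage of the rose $\bigcup a_j$. It has $dn$ edges, and each of its faces contains at most one marked point. By walking around a spanning tree of the dual graph, we find a Jordan curve through $Q$ that crosses this preimage at most $Cdn$ times. Let $u\in G$ take the unit circle to this curve. Then $f_0=f\circ u$ has a recursion of length at most $(Cdn)^C$.

Lemma~\ref{l:size} gives $\|u\|\le\|f\|+\|f_0\|\lesssim B$. The code of $f$ is the recursion of $f_0$ together with the code of $u$. Applying $u$ to the words of this recursion gives a recursion for $f$.
\end{proof}

In particular, there are finitely many self-maps of a marked sphere with given degree and bounded size $\|F\|$.

\section{The geometry of a decomposition}

Say that $x\in\cT$ is \emph{$R$-adapted} to $\Gamma$ if $\dep(x)\le R$ and $\Ext_x(\gamma)\le e^R$ for all $\gamma\in\Gamma$. The next lemma is a weak form of Minsky's product regions theorem \cite{Min}. We prove it because we need to know how the constants depend on $n$.

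\begin{lemma}\label{l:prod}
Let $\Gamma$ be a multicurve and $R\ge1$.
\begin{itemize}
\item[(a)] If $z\in\cT_\Gamma$ and $\dep(z)\le R$, there is a $\lesssim R$-adapted point $x$ with $d_T(\pi x,z)\le c$. Curves of length less than $1/2$ in $z$ satisfy $\Ext_x\le c$.
\item[(b)] If $x,x'$ are $R$-adapted and $d_T(\pi x,\pi x')\le R$, then $d_T(x,tx')\lesssim R$ for some $t\in\ZZ^\Gamma$.
\item[(c)] Let $\Gamma$ be stable for an admissible map $F$. If $\ell_x\le\eps d^{-n}$ on $\Gamma$, then $d_T(\pi\sigma_Fx,\sigma_\Gamma\pi x)\le c$. If $x$ is $R$-adapted, this distance is $\lesssim R$.
\item[(d)] If $x$ is $R$-adapted and $t\in\ZZ^\Gamma$, then $d_T(x,tx)\lesssim R+\log(1+|t|)$. If $o$ is $R$-adapted, then $\log(1+|t|)\lesssim R+\|t\|$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x$ be $R$-adapted. The square root of extremal length is subadditive, so the whole multicurve has extremal length at most $n^2e^R$. Its Jenkins--Strebel annuli are disjoint and have moduli at least $e^{-R}/n^2$. Stretching them moves $x$ by $\lesssim R$ to a point where $\ell\le\eps d^{-n}$ on $\Gamma$. We call this \emph{shortening} $\Gamma$.

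(d) For the first bound, perform the twists inside these annuli. For the second, given $\gamma\in\Gamma$, choose $\beta_j$ crossing it. By \cite[Lemma 4.2]{Iv} we have $i(t\beta_j,\beta_j)\ge|t_\gamma|-2$. Now apply (T1) and (T2).

(c) After shortening, it is enough to prove the first claim. Represent $\Gamma$ by geodesics. Each half of the collar of such a geodesic has modulus at least $d^n$, so its preimages have modulus at least $1$. We may take $F_Y=F$ on $Y'$ and on the half-collars adjoining it. The two complex structures to be compared on $(S^2,Q_Y)$ agree there, and Lemma~\ref{l:cap} applies.

(a) At each $q\in Q_Y$ that represents a complementary disk of $Y$, the hyperbolic surface $z_Y$ has a standard cusp coordinate $w$. It is given by the covering of the surface by a punctured unit disk. For a small absolute constant $r$, the disks $\{|w|<r\}$ are embedded and disjoint, and they miss the collars of simple geodesics. Let $Y^r$ be their complement. Join the surfaces $Y^r$ by flat cylinders of modulus $1$, one for each curve of $\Gamma$. This defines a point $\Pl(z)\in\cT$, up to bounded distance and the action of $\ZZ^\Gamma$.

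Lemma~\ref{l:cap} gives $d_T(\pi\Pl(z),z)\le c$. The cylinders and the collars give the upper bounds on extremal lengths. Finally, consider the metric which is hyperbolic on each $Y^r$ and flat on the cylinders. It has area at most $Cn$, and every curve has length at least $ce^{-R}$ in it. Hence $\dep\Pl(z)\lesssim R$ by (T3).

(b) We prove two claims, both up to the action of $\ZZ^\Gamma$.

First, if $d_T(z,z')\le1$, then $d_T(\Pl(z),\Pl(z'))\le c$. Indeed, the extremal maps between the factors lift to $e$-quasiconformal self-maps of the unit disk in the cusp coordinates. Suppose $r$ was chosen small enough. By (Q) and a bounded radial stretch, we can modify each map inside the cusps so that it is a rotation on $\{|w|\le r\}$. The modified maps extend over the cylinders with bounded dilatation. Subdividing a geodesic, we get
$$d_T(\Pl(z),\Pl(z'))\le c\,(d_T(z,z')+1)\qquad\text{for all }z,z'.$$

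Second, $d_T(x,\Pl(\pi x))\lesssim R$. We may shorten $\Gamma$ first. Each complementary disk of a piece $Y$ is then surrounded, within $Y$, by a half-collar of large modulus. By Gr\"otzsch's inequality, the disk lies in $\{|w|<r'\}$ in the cusp coordinate of $(\pi x)_Y$. Here $r'/r$ is as small as we wish if $\eps$ is small.

Thus the surfaces $Y^r$ of $\pi x$ are disjoint subsurfaces of $x$. They are separated by unmarked annuli whose moduli are large, but have logarithm $\lesssim R$. Apply (Q) at both ends of each annulus and an affine stretch in the middle. This maps it onto the corresponding cylinder of $\Pl(\pi x)$, with the correct boundary values and with logarithmic dilatation $\lesssim R$.

The two claims imply (b).
\end{proof}

\subsection*{Tame pairs}
Fix a Thurston map $f$.

\begin{definition}
Let $\Gamma$ be an invariant obstruction for $f$. The pair $(x,\Gamma)$ is \emph{$R$-tame} if $x$ is $R$-adapted to $\Gamma$ and $\delta_{f\circ t}(x)\le R$ for some $t\in\ZZ^\Gamma$. An \emph{$R$-chain} is a finite sequence of $R$-tame pairs $(x_j,\Gamma_j)$ with $\Gamma_j\subset\Gamma_{j+1}$ and $d_T(x_j,x_{j+1})\le R$.
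\end{definition}

Choose one \emph{base piece} in each cycle of $f_*$. The \emph{base coordinates} of $z\in\cT_\Gamma$ are its components at these pieces, and those of $x\in\cT$ are the base coordinates of $\pi x$. A tuple $u=(u_Y)$ of base coordinates is \emph{$R$-good} if $\dep(u_Y)\le R$ and $\delta_F(u_Y)\le R$ for each base piece $Y$, where $F$ is its first return map.

\begin{lemma}\label{l:tame}
\begin{itemize}
\item[(a)] If $u$ is $R$-good, there is a $\lesssim R$-tame pair $(x,\Gamma)$ whose base coordinates are within $c$ of $u$. Curves of length less than $1/2$ in $u$ satisfy $\Ext_x\le c$.
\item[(b)] The base coordinates of an $R$-tame pair are $\lesssim R$-good.
\item[(c)] Two $R$-tame pairs $(x,\Gamma)$ and $(x',\Gamma)$ whose base coordinates are within $R$ of each other are joined by a $\lesssim R$-chain.
\end{itemize}
\end{lemma}

\begin{proof}
Let $x$ be $R$-adapted. If $(x,\Gamma)$ is $R$-tame, then $\delta_\Gamma(\pi x)\lesssim R$ by Lemma~\ref{l:prod}(c) applied to $f\circ t$.

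Conversely, suppose $\delta_\Gamma(\pi x)\le R$. Every curve of $\Gamma$ is a pullback of a curve of $\Gamma$, so $\sigma_fx$ is $\lesssim R$-adapted by \eqref{e:pull} and \eqref{e:dep}. Lemma~\ref{l:prod}(c) gives $d_T(\pi x,\pi\sigma_fx)\lesssim R$. Since $\sigma_{f\circ t}=t^{-1}\sigma_f$, Lemma~\ref{l:prod}(b) shows that $(x,\Gamma)$ is $\lesssim R$-tame.

Given $u$, let $z(u)\in\cT_\Gamma$ have base coordinates $u$ and satisfy $z_Y=\sigma_{f_Y}(z_{f_*Y})$ at all other pieces. The map $u\mapsto z(u)$ is $1$-Lipschitz. If $u$ is $R$-good, then $\delta_\Gamma(z(u))\le R$, and $\dep z(u)\lesssim R$ by \eqref{e:dep}. So Lemma~\ref{l:prod}(a) proves (a).

Now let $z$ be any point with base coordinates $u$. The triangle inequality along the orbits of $f_*$ gives
$$\delta_F(u_Y)\le n\,\delta_\Gamma(z),\qquad d_T(z,z(u))\le n\,\delta_\Gamma(z).$$
The first inequality and \eqref{e:dep} prove (b).

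In (c), the second inequality gives $d_T(\pi x,\pi x')\lesssim R$. Hence $d_T(x,tx')\lesssim R$ for some $t\in\ZZ^\Gamma$. Pass from $tx'$ to $x'$ one Dehn twist at a time. All the intermediate points are $R$-adapted and have the same projection, so they are $\lesssim R$-tame. The steps have length $\lesssim R$ by Lemma~\ref{l:prod}(d).
\end{proof}

\section{Orbits of first return maps}

In this section $F$ is an admissible self-map of a marked sphere, and $\sigma=\sigma_F$, $\delta=\delta_F$. For $R\ge1$, let $S_R(x)$ be the set of curves $\alpha$ such that $\alpha$ and all its iterated pullbacks have $\ell_x<e^{-R}$. This is a stable multicurve. Call $x$ \emph{$R$-free} if $S_R(x)$ is not an obstruction.

An $R$-free point is $R'$-free for every $R'\ge R$. If $x$ is not $R$-free, then $S_R(x)$ contains a nonempty invariant obstruction.

\subsection*{An a priori bound}
The following is a quantitative form of the main estimate in \cite{DH}.

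\begin{lemma}\label{l:lyap}
There are $R_1\lesssim R$ and $\theta=\theta(d,n)<1$ such that the following holds whenever $\delta(x)\le R$.
\begin{itemize}
\item[(a)] Every curve with $\ell_x<e^{-R_1}$ belongs to $S_R(x)$.
\item[(b)] If $x,\sigma x,\dots,\sigma^kx$ are $R$-free, then
$e^{\dep(\sigma^kx)}\le e^{R_1}\bigl(1+\theta^ke^{\dep(x)}\bigr)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Put $R'=R+n(R+n\log d)$ and suppose $\ell_x(\alpha)<e^{-R'}$. By \eqref{e:pull} and (T1), each pullback multiplies $\ell_x$ by at most $d^ne^R$. So the pullbacks of $\alpha$ of order at most $n$ have length less than $e^{-R}$, and are therefore disjoint. The set of pullbacks of order at most $i$ grows with $i$ and has at most $n-3$ elements for $i\le n$. It thus stabilizes before $i=n$, and $\alpha\in S_R(x)$.

(b) Write $x_j=\sigma^jx$ and $S_j=S_R(x_j)$. Note that $\delta(x_j)\le R$. For $\eta\in S_j$, let $\lambda(\eta)$ be the sum of all entries of $\sum_{i\ge0}M^i\eta$. This number does not depend on $j$, and
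$$\lambda(\eta)=1+\sum_\gamma M(\gamma,\eta)\lambda(\gamma).$$
It is a column sum of $(I-M|_{S_j})^{-1}$. The entries of $M$ lie in $(d!)^{-n}\ZZ$ and are at most $d^n$. Cramer's rule gives $1\le\lambda\le\Lambda$, where $\Lambda=\Lambda(d,n)$ and $\log\Lambda\lesssim1$.

Put $V_j=\sum_{\eta\in S_j}\lambda(\eta)/\ell_{x_j}(\eta)$. Curves outside $S_j$ have $1/\ell_{x_j}\le e^{R'}$. Summing \eqref{e:DH} over $\gamma\in S_{j+1}$ with weights $\lambda(\gamma)$, we get
$$V_{j+1}\le\sum_{\eta\in S_j}\frac{\lambda(\eta)-1}{\ell_{x_j}(\eta)}+E\le\Bigl(1-\frac1\Lambda\Bigr)V_j+E,\qquad \log E\lesssim R .$$
Hence $V_k\le\theta^kV_0+\Lambda E$ with $\theta=1-1/\Lambda$. It remains to note that $V_0\le n\Lambda e^{\dep(x)}$ and $e^{\dep(x_k)}\le1+e^{R'}+V_k$.
\end{proof}

\subsection*{Orbits of bounded depth}
We shall use the following compactness argument twice. Suppose that $\dep(x_k)$ and $\delta(x_k)$ are bounded. Choose $g_k\in G$ so that $g_k^{-1}x_k$ is bounded. By Lemma~\ref{l:code}, the maps $F^{g_k}$ range over a finite set. So along a subsequence we have
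\begin{equation}\label{e:limit}
F^{g_k}=F',\qquad g_k^{-1}x_k\to x' .
\end{equation}

\begin{lemma}\label{l:limit}
Let $\deg F\ge2$, and suppose that the orbit $\sigma^kx$ has bounded depth. Then $\rho=\lim\delta(\sigma^kx)$ is zero, or else $F$ is a $(2,2,2,2)$-map and $\rho=d_T(\bar x,A_F\bar x)$.
\end{lemma}

\begin{proof}
The argument is that of \cite{DH,BCT}. Apply \eqref{e:limit} to the orbit. Then $\delta_{F'}=\rho$ along the whole orbit of $x'$.

Suppose $\rho>0$. Let $q$ be the quadratic differential of the Teichm\"uller map from $x'$ to $\sigma_{F'}x'$. The lifts of this map by the iterates of $F'$ are all extremal. By Teichm\"uller's uniqueness theorem, the set $Z_j$ of poles of the $j$-th pullback of $q$ consists of marked points.

We have $\#Z_j\ge4$, and $Z_{j+1}$ is the set of noncritical preimages of $Z_j$. The Riemann--Hurwitz formula gives
$$\#Z_{j+1}-4\ge\deg F\cdot(\#Z_j-4).$$
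Equality holds only if all critical points are simple and map into $Z_j$. Since $\#Z_j$ is bounded, we have $\#Z_j=4$ and equality for every $j$. Hence each $Z_j$ contains the postcritical set $P$.

A point of $Z_j\sm P$ would produce arbitrarily many poles in later pullbacks, so $Z_j=P$. Thus $F'$ is a $(2,2,2,2)$-map, and the Teichm\"uller map is also extremal rel $P$. Therefore $\rho=d_T(\bar x',A_{F'}\bar x')$. This equals $d_T(\bar x,A_F\bar x)$, because $A_F$ is an isometry.
\end{proof}

For a homeomorphism $F$ we use instead the \emph{midpoint sequence}, in which $x_{k+1}$ is the midpoint of the geodesic $[x_k,\sigma x_k]$. It satisfies
\begin{equation}\label{e:mid}
\delta(x_{k+1})\le d_T(x_{k+1},\sigma x_k)+d_T(\sigma x_k,\sigma x_{k+1})=\delta(x_k).
\end{equation}

\begin{lemma}\label{l:mid}
A midpoint sequence of bounded depth comes arbitrarily close to a fixed point of $\sigma$ or to a geodesic line translated by $\sigma$. In particular, $F$ is periodic or pseudo-Anosov.
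\end{lemma}

\begin{proof}
Apply \eqref{e:limit}. Geodesics depend continuously on their endpoints, so equality holds in \eqref{e:mid} for $F'$ and $x'$. If $x'$ is not fixed, then the segment $[x',\sigma_{F'}x']$ and its image fit together into a geodesic. The line through them is translated by $\sigma_{F'}$. Now apply $g_k$. The last assertion is Bers' theorem \cite{Bers}.
\end{proof}

\begin{proposition}\label{p:find}
There is $R_2\lesssim R$ with the following property. Suppose that $F$ is not elementary and $\delta(x)\le R$. Then there are points $x=x_0,\dots,x_k$ such that $x_k$ is not $R$-free and
$$d_T(x_j,x_{j+1})\le R,\qquad \delta(x_j)\le\delta(x),\qquad\dep(x_j)\le\dep(x)+R_2 .$$
\end{proposition}

\begin{proof}
Follow the orbit of $x$ if $\deg F\ge2$, and the midpoint sequence if $\deg F=1$. While the points are $R$-free, Lemma~\ref{l:lyap} bounds their depth by $\dep(x)+R_1+1$. For $\deg F=1$ this uses part (a): every nonempty stable multicurve is an obstruction, so $S_R$ is empty at an $R$-free point.

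If all the points were $R$-free, then $F$ would be elementary, by Theorem~\ref{t:sel} or by Lemma~\ref{l:mid}. Stop at the first point which is not $R$-free. The last step adds at most $R$ to the depth.
\end{proof}

\subsection*{Elementary maps}
Let $X(R)=\{x:\dep(x)\le R,\ \delta(x)\le R\}$.

\begin{proposition}\label{p:conn}
If $F$ is elementary, then for some $R'\lesssim R$ any two points $x,y\in X(R)$ are joined by a finite sequence in $X(R')$ with steps of length at most $R'$.
\end{proposition}

\begin{proof}
{\bf Case I:} $\deg F\ge2$. We first find a path $\omega$ from $x$ to $y$ and a number $R_0$, with $R+1\le R_0\lesssim R$, such that every $\sigma^k\omega$ consists of $R_0$-free points. If $F$ is not a $(2,2,2,2)$-map, any path will do.

Otherwise, let $\Omega\subset\HH$ be the set where $d_T(\zeta,A_F\zeta)\le R$ and every slope fixed by $A_F$ has extremal length at least $e^{-R''}$. By \eqref{e:dep}, we can choose $R''\lesssim R$ so that $\bar x,\bar y\in\Omega$. The set $\Omega$ is $A_F$-invariant. It is also path connected:
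\begin{itemize}
\item it is convex if no slope is fixed;
\item it is a region between two horocycles if $A_F$ is parabolic and fixes a slope;
\item it is the complement of disjoint horoballs if $A_F$ is the identity.
\end{itemize}
The forgetful map is a fibration with connected fibers, so we can take $\omega$ lying over $\Omega$.

The curves of a simple obstruction have a common slope, and this slope is fixed by $A_F$. Over $\Omega$ these curves therefore have $\Ext\ge e^{-R''}$. By (T3), a suitable $R_0$ exists.

Apply Lemma~\ref{l:lyap}(b) with a parameter exceeding both $R_0$ and $\max_\omega\delta$. It shows that each point of $\omega$ has an orbit of bounded depth. By Lemma~\ref{l:limit}, the continuous functions $\delta\circ\sigma^k$ decrease on $\omega$ to a limit which is at most $R$. By compactness, $\delta\le R+1$ on $\sigma^k\omega$ for some $k$.

Now apply Lemma~\ref{l:lyap}(b) with parameter $R_0$. After increasing $k$, the depth on $\sigma^k\omega$ is $\lesssim R$. The same lemma bounds the depth along the orbits of $x$ and $y$. These two orbits and the path $\sigma^k\omega$ give the required sequence.

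{\bf Case II:} $F$ is pseudo-Anosov. There is no nonempty stable multicurve. By Lemma~\ref{l:lyap}(a), the inequality $\delta\le R$ implies $\dep\lesssim R$. By Lemma~\ref{l:mid}, the midpoint sequences of $x$ and $y$ come within distance $1$ of the axis of $F$. The axis is unique, and $\delta$ takes its minimum value on it. Join the two sequences along the axis.

{\bf Case III:} $F$ is periodic. Its order is at most $n$. We claim that $x$ is within $\lesssim R$ of a fixed point of $\sigma$. After a conjugation we may assume $d_T(x,o)\lesssim R$. Then $\|F^i\|\lesssim R$ for all $i$. By (T2), the curves $F^i(\beta_j)$ have intersection numbers whose logarithms are $\lesssim R$.

Realize $F$ as an isometry of some hyperbolic metric, and draw these curves as geodesics. They cut the sphere into disks, each with at most one marked point. Cone off each disk, from its marked point if it has one, and subdivide barycentrically twice. We obtain an $F$-invariant triangulation with $m$ triangles, where $\log m\lesssim R$.

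Making the triangles equilateral defines a fixed point $\hat x$ of $\sigma$. In this metric each $\beta_j$ has an unmarked annular neighborhood of width at least $c$, so $\Ext_{\hat x}(\beta_j)\le Cm$. The claim follows from \eqref{e:fill}. Define $\hat y$ in the same way.

The fixed set of $\sigma$ is the image of $\sigma_\varpi$, where $\varpi$ is the quotient map by a rotation representing $F$. The quotient sphere is marked by the images of the marked points and by the branch values. Every curve of the quotient has a pullback. So by \eqref{e:pull}, the preimages of $\hat x$ and $\hat y$ under $\sigma_\varpi$ have depth $\lesssim R$.

By Lemma~\ref{l:base}, these preimages are within $\lesssim R$ of the orbit of the base point of the quotient. Any two points of that orbit are joined by applying standard half-twists, and each such step has length $\lesssim1$ by \eqref{e:fill}. Now apply $\sigma_\varpi$ to the resulting sequence and use \eqref{e:dep}.
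\end{proof}

\section{Peak reduction}

\subsection*{Reaching a terminal multicurve}

\begin{proposition}\label{p:first}
If $\|f\|\le D$ and $D\ge1$, there is a $\lesssim D$-chain from $(o,\emptyset)$ to a pair $(x,\Gamma)$ with $\Gamma$ terminal.
\end{proposition}

\begin{proof}
Let $c$ and $\eps$ be as in Lemma~\ref{l:prod}(c), and put
$$R=n(D+nc)+\log(d^n/\eps)+1,\qquad R_3=R_2+\log(Cn)+\dep(o).$$
Both numbers are $\lesssim D$. We construct invariant obstructions $\emptyset=\Gamma_0\subsetneq\Gamma_1\subsetneq\cdots$ and tuples $u^j$ of base coordinates, starting from $u^0=o$. They will satisfy
\begin{equation}\label{e:ind}
\delta_F(u^j_Y)\le k_Y(D+jc),\qquad \dep(u^j_Y)\le(j+1)R_3
\end{equation}
for each base piece $Y$ of $\Gamma_j$, with period $k_Y$ and first return map $F$. Since $j$ and $k_Y$ are at most $n$, the first bound is at most $R$.

Suppose that $\Gamma_j$ is not terminal, and choose a base piece $Y$ whose first return map $F$ is not elementary. Move $u^j_Y$ along the sequence of Proposition~\ref{p:find}, keeping the other coordinates fixed. Call the final tuple $v$. Then $F$ has an invariant obstruction $\Delta\ne\emptyset$ whose curves have length less than $e^{-R}\le\eps d^{-n}$ at $v_Y$. Put $\Gamma_{j+1}=\Gamma_j\vee\Delta$.

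The other cycles are unchanged, and we keep their coordinates. The new cycles correspond to the cycles of $F_*$ on the pieces of $\Delta$. Choose their base pieces inside $Y$, and take their coordinates from $\pi_\Delta v_Y$. This defines $u^{j+1}$.

Consider a new base piece of period $k$ under $F_*$. Its period under $f_*$ is $kk_Y$. By Lemma~\ref{l:prod}(c), its first return map moves its coordinate by at most
$$k\bigl(\delta_F(v_Y)+c\bigr)\le kk_Y\bigl(D+(j+1)c\bigr).$$
The depth bound follows from Proposition~\ref{p:find} and \eqref{e:dep}. Thus \eqref{e:ind} persists. After at most $n-3$ steps we reach a terminal multicurve.

All the tuples used are $\lesssim D$-good, with a bound independent of $j$. Lift each of them to a tame pair by Lemma~\ref{l:tame}(a), taking $(o,\emptyset)$ for $u^0$. For a fixed $j$, consecutive lifts are joined by Lemma~\ref{l:tame}(c).

It remains to pass from $\Gamma_j$ to $\Gamma_{j+1}$. Let $(x,\Gamma_j)$ be the lift of $v$, and let $t\in\ZZ^{\Gamma_j}$ satisfy $\delta_{f\circ t}(x)\lesssim D$. The curves of $\Delta$ have $\Ext_x\le c$. Every new curve of $\Gamma_{j+1}$ arises from $\Delta$ by at most $n$ pullbacks under $f$. These are also pullbacks under $f\circ t$, since $t$ fixes all curves of $\Gamma_{j+1}$.

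By \eqref{e:pull} and (T1), the new curves have $\log\Ext_x\lesssim D$. So $(x,\Gamma_{j+1})$ is $\lesssim D$-tame. Its base coordinates are within $c$ of $u^{j+1}$, and Lemma~\ref{l:tame}(c) joins it to the lift of $u^{j+1}$.
\end{proof}

\begin{proposition}\label{p:second}
If $\Gamma$ is terminal, any two $R$-tame pairs $(x,\Gamma)$ and $(y,\Gamma)$ are joined by a $\lesssim R$-chain.
\end{proposition}

\begin{proof}
Their base coordinates are $\lesssim R$-good by Lemma~\ref{l:tame}(b). Join them one coordinate at a time using Proposition~\ref{p:conn}. Then apply Lemma~\ref{l:tame}(a) and (c).
\end{proof}

\subsection*{Control of the twisting}
A chain controls the conjugates of $f$ only up to twists, which may be very large. We now remove this defect.

Fix $B\ge\max(1,\dep(o))$. A \emph{state} is a pair $(\phi,\Gamma)$, where $\phi$ is a Thurston map with $\|\phi\|\le B$ and $\Gamma$ is an ordered multicurve with $\Ext_o\le e^B$ on its curves. Let $m$ be the number of states. By Lemma~\ref{l:code}, $\log m\lesssim B$. The ordering identifies $\ZZ^\Gamma$ with a coordinate subgroup of $\ZZ^n$.

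A \emph{move} from $(\phi,\Gamma)$ to $(\phi',\Gamma')$ is a pair $(h,t)\in G\times\ZZ^{\Gamma'}$ such that $\|h\|\le B$, the list $h^{-1}\Gamma$ is an initial segment of $\Gamma'$, and $\phi^h=\phi'\circ t$. We call $t$ the \emph{vector} of the move. We have $\|t\|\le\|\phi^h\|+\|\phi'\|\le4B$. By Lemma~\ref{l:prod}(d), $|t|\le V$ for a constant $V$ with $\log V\lesssim B$.

For every $s\in\ZZ^\Gamma$ we have
\begin{equation}\label{e:move}
(\phi\circ s)^h=\phi'\circ(s+t),\qquad \|\phi\circ s\|\lesssim B+\log(1+|s|).
\end{equation}
So a walk of moves starting at $(\phi,\Gamma)$ gives a sequence of conjugates of $\phi$. Their sizes are $\lesssim B$, provided the partial sums $s$ of the vectors satisfy $\log(1+|s|)\lesssim B$.

An $R$-chain $(x_j,\Gamma_j)$ for $f$ gives a walk, for a suitable $B\lesssim R$. To see this, choose $t_j\in\ZZ^{\Gamma_j}$ with $\delta_{f\circ t_j}(x_j)\le R$, and choose $g_j\in G$ with $d_T(x_j,g_jo)\lesssim R$. Order the curves by their first appearance. Then the pairs
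$$\bigl((f\circ t_j)^{g_j},\ g_j^{-1}\Gamma_j\bigr)$$
are states, and consecutive ones are related by the moves $(g_j^{-1}g_{j+1},\ t_j-t_{j+1})$.

\begin{proof}[Proof of Main Theorem II]
Convert the chain of Proposition~\ref{p:first} into a walk from $(f,\emptyset)$ to a state $(\phi,\Gamma)$. Here $\Gamma$ is terminal for $\phi$, because twisting about $\Gamma$ does not change the patched maps.

Erase the loops of this walk. At most $m$ moves remain, so all partial sums have norm at most $mV$. By \eqref{e:move}, $f$ is joined in the required way to a map $f'=\phi\circ s$ with $s\in\ZZ^\Gamma$. The multicurve $\Gamma$ is still terminal for $f'$, so it contains $\Gamma^*(f')$. Thus $\|f'\|\lesssim D$, and $o$ is $\lesssim D$-adapted to $\Gamma^*(f')$. Obtain $g'$ from $g$ in the same way.

Write $g'=(f')^h$ and $\Gamma^*=\Gamma^*(f')$. By Corollary~\ref{c:star}, $h^{-1}\Gamma^*=\Gamma^*(g')$. Hence $(o,\Gamma^*)$ and $(ho,\Gamma^*)$ are both $\lesssim D$-tame for $f'$, with trivial twists. Join them by Proposition~\ref{p:second}.

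Convert this chain into a walk for a new $B\lesssim D$. At its two ends take $t_j=0$, and take $g_j=1$ and $g_j=h$ respectively. We obtain a walk from $(f',\Gamma^*)$ to $(g',h^{-1}\Gamma^*)$ whose vectors sum to zero. All its multicurves have the same cardinality, so each move can be reversed, with the opposite vector.

Choose a spanning tree in the graph traced by this walk. Let $v_0$ be the total vector of the tree path from the first state to the last. Each edge outside the tree determines a loop based at the first state, with at most $2m$ moves. Since the walk has total vector zero,
$$v_0+v_1+\dots+v_r=0,$$
where each $v_i$ with $i\ge1$ is the total vector of such a loop or of its reverse. All these vectors have norm at most $2mV$.

By the Steinitz lemma \cite{GS}, vectors of norm at most $\rho$ in $\mathbb R^n$ with zero sum can be ordered so that all partial sums have norm at most $n\rho$. A cyclic shift puts $v_0$ last and at most doubles this bound. Traverse the loops in this order, and then the tree path. The new walk has total vector zero, and all its partial sums have norm at most $(4n+2)mV$. By \eqref{e:move}, it joins $f'$ to $g'$ through conjugates of size $\lesssim D$.
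\end{proof}

\section{The algorithm}

\begin{proof}[Proof of Main Theorem I]
By Lemma~\ref{l:size} and Main Theorem II, there is $B\lesssim\log N$ such that $f$ and $g$, if equivalent, are joined by conjugations with all sizes at most $B$. Form a graph whose vertices are $f$, $g$ and the codes of recursions from Lemma~\ref{l:code}. Join $\phi$ to $\phi'$ if $\phi\circ h=h\circ\phi'$ for some encoded mapping class $h$. Then $f$ and $g$ are equivalent if and only if they lie in the same component. A string which does not encode a Thurston map does no harm, since it cannot be reached from $f$.

We check that adjacency can be tested in space $\lesssim B$. We go through the codes $h$ one by one. Recursions for $\phi\circ h$ and $h\circ\phi'$ can be compared as follows: apply $h$ to the words of $\phi'$, and lift the words $h(a_j)$ through $\phi$. The resulting words have logarithmic length $\lesssim B$, and their letters are recomputed when needed. We must decide whether the two systems of words differ by a renumbering and a change of connecting paths.

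The monodromy is transitive. So the renumbering is determined by the image of one index, and the change of paths by its value $w$ at that index. The condition on $w$ is that it conjugate one explicit tuple in a free group to another. The first tuple generates the group, so it contains two noncommuting words $a$ and $b$.

If $w^{-1}aw=a'$, then $w$ carries the axis of $a'$ to the axis of $a$. Hence $w=a^kuv^{-1}$, where $u$ and $v$ are prefixes of $a$ and $a'$. The equation for $b$ bounds $|k|$ by a multiple of the total length. We try all such $w$, using the fact that the word problem in free groups is solvable in logarithmic space \cite{LZ}.

The graph has $N^{p(d,n)}$ vertices for a polynomial $p$. Breadth-first search gives the time bound, and Savitch's algorithm for reachability gives the space bound.
\end{proof}

The same search gives a bound for the problem of \cite{BBY}.

\begin{corollary}
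For a Thurston map $f$ which is not a $(2,2,2,2)$-map, equivalence to a rational map can be decided within the bounds of Main Theorem I.
\end{corollary}

\begin{proof}
Such a map is equivalent to a rational map if and only if it has no obstruction \cite{DH,BCT}. If it has one, every terminal multicurve is nonempty. The first part of the proof of Main Theorem II then gives a vertex in the component of $f$ with an obstruction satisfying $\log\Ext_o\lesssim\log N$. Search for such a vertex and multicurve. The Thurston matrix is computed by lifting words and comparing conjugacy classes.
\end{proof}

\section{Hardness of Thurston equivalence}

Since $N\ge dn$, Main Theorem I places the problem in PSPACE. To prove Main Theorem III we reduce an arbitrary language in PSPACE to it.

Computing by conjugating pairs of opposite monodromies goes back to \cite{OP,Moc}; see also \cite{KS}. The commutator trick is Barrington's \cite{Bar}. The additional point here is that the covering must have genus zero.

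\subsection*{Reversible circuits}
A Toffoli gate flips one bit if two other bits both equal $1$. The following lemma is a variant of known results on iterated reversible computation; cf.\ \cite{Epp}.

\begin{lemma}\label{l:circuit}
Fix a language in {\rm PSPACE}. From an input word one can construct, in polynomial time, a circuit of NOT and Toffoli gates computing a permutation $\Pi$ of $\{0,1\}^m$, and two strings $u,u'$, with the following property. If the word is in the language, then $u'$ lies in the $\Pi$-orbit of $u$. Otherwise, $u$ and $u'$ have different periods.
\end{lemma}

\begin{proof}
By Bennett \cite{Ben2}, the language is decided in polynomial space by a reversible Turing machine whose initial configuration has no predecessor. Add to each configuration a direction and two bits $p,q$. Define a bijection by the following rules.
\begin{itemize}
\item Going forward, pass to the successor. If there is none, reverse direction, and flip $p$ if the configuration is accepting.
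\item Going backward, pass to the predecessor. If there is none, reverse direction and replace $q$ by $p+q$.
\end{itemize}
This bijection and its inverse are computable in polynomial time. Hence it is computed by a circuit of the required kind, with auxiliary bits that begin and end at $0$ \cite{Ben1,Tof}.

Let $u$ and $u'$ be the initial configuration, directed forward, with $(p,q)=(0,0)$ and $(1,0)$ respectively. If the machine rejects, a round trip acts by $(p,q)\mapsto(p,p+q)$. The period of $u'$ is then twice that of $u$. If the machine accepts, successive round trips give $(0,0)\mapsto(1,1)\mapsto(0,1)\mapsto(1,0)$.
\end{proof}

\subsection*{Circuits as braids}
Consider permutations of the $m+3$ letters $0,1,2,e_1,\dots,e_m$. Put $\kappa=(1\;2)$ and $\lambda=(0\;2)$. To a string $b\in\{0,1\}^m$ associate the transpositions $\tau_i=(e_i\;b_i)$ and the tuple
$$r(b)=(\kappa,\kappa,\lambda,\lambda,\tau_1,\tau_1,\dots,\tau_m,\tau_m).$$
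This tuple is transitive, has product $1$, and consists of $2(m+3)-2$ transpositions. It is therefore the monodromy of a covering of $S^2$ by a sphere. Different strings give non-conjugate tuples, since a permutation commuting with $\kappa$ and $\lambda$ fixes $0$, $1$ and $2$.

The standard generators of the braid group act on tuples by the Hurwitz moves $(x,y)\mapsto(xyx^{-1},x)$.

\begin{lemma}\label{l:braid}
From the circuit one can construct, in polynomial time, a braid word $\varphi$ such that $\varphi\cdot r(b)=r(\Pi(b))$ for all $b$.
\end{lemma}

\begin{proof}
A pair $(\tau,\tau)$ has product $1$. It can therefore pass a neighboring entry $x$ in two ways, neither of which changes $x$. One leaves the pair unchanged, and the other conjugates it by $x$. So the pair $(\tau_k,\tau_k)$ can be conjugated by any other entry, and returned to its place, by $O(m)$ generators which do not depend on $b$. Repeating this, we can conjugate it by any word in the other entries.

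Conjugation by $\lambda\kappa\lambda=(0\;1)$ is a NOT gate on bit $k$. For a Toffoli gate with controls $i$ and $j$, put $c_i=(\tau_i\kappa)^2$. If $b_i=0$, then $c_i=1$. If $b_i=1$, then $c_i$ is a $3$-cycle on $\{e_i,1,2\}$. A direct computation gives
$$\lambda[c_i,c_j]\lambda=\begin{cases}(0\;1)(e_i\;e_j)&\text{if }b_i=b_j=1,\\ 1&\text{otherwise.}\end{cases}$$
Conjugating $\tau_k$ by this word performs the gate.
\end{proof}

Write $\varphi=s_{L-1}\cdots s_0$ as a product of standard generators and their inverses. Let $U$ be a closed disk containing $L$ blocks of $2m+4$ marked points each. Let $\Phi$ be the braid in $U$ which performs $s_j$ in block $j$, for all $j$ at once, and then shifts the blocks cyclically. Let $\hat r(b)$ be the tuple which equals $r(b)$ in block $0$ and is trivial in the other blocks.

Shifting past trivial entries changes nothing, so
$$\Phi^L\cdot\hat r(b)=\hat r(\Pi(b)).$$
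Moreover, the period under $\Phi$ of the conjugacy class of $\hat r(b)$ is $L$ times the period of $b$ under $\Pi$.

\subsection*{Braids as Thurston maps}
Mark two more points outside $U$ and join them by an arc $I$ disjoint from $U$. Let $r$ be a tuple in the braid orbit of some $\hat r(b)$, and let $C_r\to S^2$ be the covering with this monodromy. It is trivial outside $U$, and $C_r$ is a sphere.

We use a variant of the blow-up of Pilgrim and Tan \cite{PT}. Open $I$ into a disk $W$ disjoint from $U$. Fix a homeomorphism $S^2\sm W\to S^2\sm I$ which is the identity on $U$ and extends to fix the two endpoints. Identify $W$ with the sphere $C_r$ slit along the copy of $I$ in sheet $0$, and map it by the covering projection.

This defines a map $f_r$ of degree $m+4$. It fixes all marked points, and the endpoints of $I$ are critical. It is well defined up to isotopy, because $W$ has no marked points in its interior. For every braid $h$ in $U$ we have
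\begin{equation}\label{e:hurwitz}
hf_rh^{-1}=f_{h\cdot r}.
\end{equation}
Indeed, the two sides agree outside $W$ and are isomorphic coverings on $W$.

\begin{proof}[Proof of Main Theorem III]
Take $u,u'$ from Lemma~\ref{l:circuit}, and put
$$f=\Phi\circ f_{\hat r(u)},\qquad g=\Phi\circ f_{\hat r(u')}.$$
The braid $\Phi$ is a block shift composed with disjointly supported half-twists. So both maps have recursions, and piecewise linear models, that can be written down in polynomial time. Their postcritical set is the whole marked set.

If $u'=\Pi^j(u)$, then $\Phi^{jL}f\Phi^{-jL}=g$ by \eqref{e:hurwitz}.

Conversely, suppose that $hfh^{-1}=g$. For both maps, the only essential component of the preimage of $\partial U$ is $\partial U$ itself, and it has degree $1$. So $\{\partial U\}$ is an invariant obstruction. One of its first return maps is $\Phi$. The other acts on a sphere with three marked points and is therefore elementary.

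Neither $f$ nor $g$ is elementary, since each is obstructed and has a fixed critical point. By Theorem~\ref{t:sel}, $\Gamma_f=\Gamma_g=\{\partial U\}$. The mapping class $h$ preserves this curve and the pair of fixed critical points, so it preserves $U$.

Thus $h$ induces a braid $h_U$, defined modulo the full twist, which commutes with $\Phi$ modulo the full twist. The full twist acts trivially on tuples with product $1$. Comparing the monodromies of $f$ and $g$ over $U$, we see that $h_U\Phi\cdot\hat r(u)$ is conjugate to $\Phi\cdot\hat r(u')$. The conjugacy classes of $\hat r(u)$ and $\hat r(u')$ therefore have the same period under $\Phi$. So $u$ and $u'$ have the same period under $\Pi$.

By Lemma~\ref{l:circuit}, $f$ and $g$ are equivalent exactly when the input word belongs to the language.
\end{proof}

\section{Concluding remarks}

We have not computed the polynomial $p$, and the algorithm is not meant to be practical. Two questions are left open by the results above.

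First, the reduction in Main Theorem III lets both $d$ and $n$ grow. We do not know whether a bound on only one of them gives polynomial time.

Second, our descriptions are explicit, like those of \cite{BBY,SY}. Suppose instead that a map is given as a fixed Thurston map composed with a word of length $L$ in the generators of $G$, as in the twisted rabbit problem \cite{BN}. Its size is then $O(L)$, and Main Theorem II gives an algorithm exponential in $L$. A bound polynomial in $L$ does not follow from our method, which counts conjugates and does not estimate how fast the orbits move.

\begin{thebibliography}{BLM}

\bibitem[Bar]{Bar} D.~Barrington, \emph{Bounded-width polynomial-size branching programs recognize exactly those languages in $NC^1$}, J. Comput. System Sci. 38 (1989).

\bibitem[BD1]{BD1} L.~Bartholdi and D.~Dudko, \emph{Algorithmic aspects of branched coverings}, Ann. Fac. Sci. Toulouse Math. 26 (2017).

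\bibitem[BD2]{BD2} L.~Bartholdi and D.~Dudko, \emph{Algorithmic aspects of branched coverings II/V}, Invent. Math. 223 (2021); arXiv:1603.04059.

\bibitem[BD3]{BD3} L.~Bartholdi and D.~Dudko, \emph{Algorithmic aspects of branched coverings III/V. Erasing maps, orbispaces, and the Birman exact sequence}, arXiv:1802.03045.

\bibitem[BN]{BN} L.~Bartholdi and V.~Nekrashevych, \emph{Thurston equivalence of topological polynomials}, Acta Math. 197 (2006).

\bibitem[Bel]{Bell} M.~Bell, \emph{The pseudo-Anosov and conjugacy problems are in NP $\cap$ co-NP}, arXiv:1410.1358.

\bibitem[Be1]{Ben1} C.~Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. 17 (1973).

\bibitem[Be2]{Ben2} C.~Bennett, \emph{Time/space trade-offs for reversible computation}, SIAM J. Comput. 18 (1989).

\bibitem[Ber]{Bers} L.~Bers, \emph{An extremal problem for quasiconformal mappings and a theorem by Thurston}, Acta Math. 141 (1978).

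\bibitem[BLM]{BLM} J.~Birman, A.~Lubotzky and J.~McCarthy, \emph{Abelian and solvable subgroups of the mapping class group}, Duke Math. J. 50 (1983).

\bibitem[BBY]{BBY} S.~Bonnot, M.~Braverman and M.~Yampolsky, \emph{Thurston equivalence to a rational map is decidable}, Mosc. Math. J. 12 (2012).

\bibitem[BCT]{BCT} X.~Buff, G.~Cui and L.~Tan, \emph{Teichm\"uller spaces and holomorphic dynamics}, Handbook of Teichm\"uller theory IV, EMS, 2014.

\bibitem[DH]{DH} A.~Douady and J.~Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993).

\bibitem[Epp]{Epp} D.~Eppstein, \emph{The complexity of iterated reversible computation}, TheoretiCS 2 (2023).

\bibitem[FPP]{FPP} W.~Floyd, W.~Parry and K.~Pilgrim, \emph{Rationality is decidable for nearly Euclidean Thurston maps}, arXiv:1812.01066.

\bibitem[GS]{GS} V.~Grinberg and S.~Sevast'yanov, \emph{Value of the Steinitz constant}, Funct. Anal. Appl. 14 (1980).

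\bibitem[Hub]{Hub} J.~Hubbard, \emph{Teichm\"uller theory and applications to geometry, topology, and dynamics}, Vol.~1, Matrix Editions, 2006.

\bibitem[Iv]{Iv} N.~Ivanov, \emph{Subgroups of Teichm\"uller modular groups}, AMS, 1992.

\bibitem[KP]{KP} J.~Kahn and I.~Park, \emph{Puncture-forgetting maps for measured foliations and applications in Teichm\"uller space and complex dynamics}, arXiv:2607.27552.

\bibitem[Kam]{Kam} A.~Kameyama, \emph{The Thurston equivalence for postcritically finite branched coverings}, Osaka J. Math. 38 (2001).

\bibitem[Ker]{Ker} S.~Kerckhoff, \emph{The asymptotic geometry of Teichm\"uller space}, Topology 19 (1980).

\bibitem[KS]{KS} G.~Kuperberg and E.~Samperton, \emph{Coloring invariants of knots and links are often intractable}, Algebr. Geom. Topol. 21 (2021).

\bibitem[LV]{LV} O.~Lehto and K.~Virtanen, \emph{Quasiconformal mappings in the plane}, Springer, 1973.

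\bibitem[LZ]{LZ} R.~Lipton and Y.~Zalcstein, \emph{Word problems solvable in logspace}, J. ACM 24 (1977).

\bibitem[Mas]{Mas} B.~Maskit, \emph{Comparison of hyperbolic and extremal lengths}, Ann. Acad. Sci. Fenn. 10 (1985).

\bibitem[Min]{Min} Y.~Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996).

\bibitem[Moc]{Moc} C.~Mochon, \emph{Anyons from nonsolvable finite groups are sufficient for universal quantum computation}, Phys. Rev. A 67 (2003).

\bibitem[OP]{OP} R.~Ogburn and J.~Preskill, \emph{Topological quantum computation}, Lecture Notes in Comput. Sci. 1509, Springer, 1999.

\bibitem[Pil]{Pil} K.~Pilgrim, \emph{Combinations of complex dynamical systems}, Lecture Notes in Math. 1827, Springer, 2003.

\bibitem[PT]{PT} K.~Pilgrim and L.~Tan, \emph{Combining rational maps and controlling obstructions}, Ergodic Theory Dynam. Systems 18 (1998).

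\bibitem[RSY]{RSY} K.~Rafi, N.~Selinger and M.~Yampolsky, \emph{Centralizers in mapping class group and decidability of Thurston equivalence}, Arnold Math. J. 6 (2020); arXiv:1902.02645.

\bibitem[RT]{RT} K.~Rafi and J.~Tao, \emph{The diameter of the thick part of moduli space and simultaneous Whitehead moves}, Duke Math. J. 162 (2013).

\bibitem[Sel]{Sel} N.~Selinger, \emph{Topological characterization of canonical Thurston obstructions}, J. Mod. Dyn. 7 (2013); arXiv:1202.1556.

\bibitem[SY]{SY} N.~Selinger and M.~Yampolsky, \emph{Constructive geometrization of Thurston maps and decidability of Thurston equivalence}, arXiv:1310.1492.

\bibitem[Tof]{Tof} T.~Toffoli, \emph{Reversible computing}, Lecture Notes in Comput. Sci. 85, Springer, 1980.

\end{thebibliography}

\end{document}
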